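\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\coker{\operatorname{coker}}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\length{\operatorname{length}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
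\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uf}{\underline{f}}
\newcommand{\us}{\underline{s}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{The Rao correspondence in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two unmixed homogeneous ideals of codimension $c$ in a polynomial ring over a field are evenly Gorenstein linked if and only if the $c$-th syzygy modules of their quotient rings are stably equivalent. In particular, every arithmetically Cohen-Macaulay subscheme of projective space is glicci, and the Hartshorne-Rao module determines the even Gorenstein liaison class of a curve in $\PP^n$. The same classification holds for module liaison, which answers a question of Nagel. Both results are also true over regular local rings containing a field. Over an arbitrary Gorenstein ring we identify the obstruction for modules as a quotient of the Grothendieck group of perfect modules, and we show that it need not vanish.
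\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec-intro}

The model for classification results in liaison theory is Rao's theorem \cite{Rao}: even liaison classes in codimension two correspond to stable equivalence classes of certain modules. For complete intersection liaison this fails in higher codimension. Since the memoir \cite{KMMNP} it has been a central question whether Gorenstein liaison restores the correspondence. The best known special case asks if every arithmetically Cohen-Macaulay subscheme of $\PP^n$ is {\em glicci}, i.e.\ in the Gorenstein liaison class of a complete intersection. Another one asks if the Hartshorne-Rao module of a curve determines its even Gorenstein liaison class (\cite{Ha-ex}, Question 1.4).

Among the schemes known to be glicci are the arithmetically Gorenstein schemes \cite{CDH}, determinantal schemes \cite{KMMNP}, \cite{Gorla}, and general sets of at most $33$ points in $\PP^3$ in characteristic zero \cite{EHS}. Generically Gorenstein, arithmetically Cohen-Macaulay schemes become glicci in a larger projective space \cite{MN}. The strongest results we know of are the recent ones of Somasundaram \cite{So}. He shows that a homogeneous Cohen-Macaulay ideal $I$ in a polynomial ring $R$ over an infinite field is glicci if $\dim R/I \leq 2$ or if $I$ is monomial.

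Nagel \cite{N-mod} extended Gorenstein liaison to unmixed modules over a Gorenstein ring. He constructed maps $\Phi_c$ and $\Psi_c$ that attach stable equivalence classes to even liaison classes of modules of codimension $c$, and he asked whether they are injective (\cite{N-mod}, Theorem 5.7 and Remark 5.11). As evidence he proved that the perfect modules of codimension one over a Gorenstein domain form a single class (\cite{N-mod}, Theorem 7.1).

In this paper we answer these questions. Let $R$ be a polynomial ring over any field or a regular local ring containing a field. We show that {\em $\Phi_c$ and $\Psi_c$ are injective for every $c$} (Corollary \ref{cor-inj}). Our main result, Theorem \ref{thm-main}, says that this remains true if only ideals are allowed in the links: {\em two unmixed ideals $I, J$ of codimension $c$ are evenly Gorenstein linked if and only if $\Phi_c(R/I) = \Phi_c(R/J)$.} Thus, every Cohen-Macaulay ideal of $R$ is glicci. For regular local rings of mixed characteristic we obtain these statements only under the assumption that the Chow groups vanish.

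The paper is organized as follows. In Section \ref{sec-syz} we show that two modules with stably equivalent $c$-th syzygies embed into a common module such that both quotients are perfect. In Section \ref{sec-perfect} we prove that, over the rings above, all perfect modules can be built from complete intersections by short exact sequences. Section \ref{sec-fibers} treats module liaison over an arbitrary Gorenstein ring. There the fibers of $\Phi_c$ and $\Psi_c$ are the orbits of a group $W_c(R)$, and the maps are injective precisely if this group is trivial (Theorem \ref{thm-fibers}). For the vertex of a three-dimensional quadric cone the group $W_3(R)$ is infinite.

The remaining sections are devoted to ideals. In Section \ref{sec-filt} we turn the construction of a perfect module from complete intersections into a filtration over a suitable, usually non-reduced, complete intersection. In Section \ref{sec-two} we show that each step of this filtration can be realized by Gorenstein links. Here we follow the method of Casanellas, Drozd, and Hartshorne \cite{CDH}, which is also the basis of \cite{So}; see Remark \ref{rem-comparison}. The pieces are put together in Section \ref{sec-ideals}.

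\section{Modules with stably equivalent syzygies} \label{sec-syz}

In this section we translate stable equivalence of syzygies into a relation between the modules themselves.

We fix a Gorenstein ring $R$ that is either local or a standard graded algebra over a field. Its (irrelevant) maximal ideal is $\fm$, and $K = R/\fm$. In the graded case all modules, ideals, and chosen elements are homogeneous, and maps have degree zero. In the local case all references to degrees and shifts are to be ignored. Modules are finitely generated unless we say otherwise.

We use prime avoidance in the following form, valid over every field. If none of the primes $\fp_1,\ldots,\fp_m \neq \fm$ contains the ideal $\fb$, then $\fb$ contains in each sufficiently large degree an element outside $\bigcup \fp_i$. Indeed, one may assume that the primes are incomparable and take $\sum b_i l_i^{e_i}$, where $b_i \in \fb$ lies in all the primes except $\fp_i$ and $l_i \notin \fp_i$ is a linear form.

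Let $1 \leq c \leq \dim R$. An {\em $E$-type resolution} of a module $M$ of codimension $c$ is an exact sequence
\begin{equation} \label{eq-E}
0 \to E \to F_{c-1} \to \ldots \to F_0 \to M \to 0
\end{equation}
with free modules $F_i$. Modules $E, E'$ are {\em stably equivalent} if $E \oplus F \cong E'(s) \oplus F'$ for some free modules $F, F'$ and some $s \in \ZZ$. The stable equivalence class of the module $E$ in \eqref{eq-E} is denoted by $\Phi_c(M)$.

Let $\cP_c$ be the class of modules of codimension at least $c$ and projective dimension at most $c$. It consists of zero and the perfect modules of codimension $c$. It is closed under extensions, kernels of epimorphisms, and direct summands. By a {\em complete intersection} of codimension $c$ we mean a module $(R/(\uf))(j)$, where $\uf = f_1,\ldots,f_c$ is a regular sequence in $\fm$.

\begin{definition} \label{def-built}
A module is {\em built from} a given set of modules in $\cP_c$ if, up to isomorphism, it is obtained from these modules and zero by finitely many steps of the following kind: pass from two terms of a short exact sequence of modules in $\cP_c$ to the third one. We write $\cB_c$ for the class of modules built from complete intersections of codimension $c$.

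A module $V$, not necessarily finitely generated, is {\em approximable} if every map from a finitely generated module to $V$ factors through a module in $\cB_c$.
\end{definition}

If $V$ is approximable, then the annihilator of each of its elements has codimension at least $c$. Since $\Tor$ commutes with direct limits, we also get
\begin{equation} \label{eq-tor}
\Tor_i^R(V, K) = 0 \quad \mbox{for all } i > c.
\end{equation}

\begin{lemma} \label{lem-kernel}
The kernel $V$ of an epimorphism $\rho: V_1 \to V_2$ of approximable modules is approximable.
\end{lemma}

\begin{proof}
Let $\xi: X \to V$ be a map, where $X$ is finitely generated. As a map to $V_1$, it factors as $X \xrightarrow{u} B_1 \xrightarrow{v_1} V_1$ with $B_1 \in \cB_c$. Applying the assumption on $V_2$ to $B_1/u(X)$, we factor $\rho v_1$ as $B_1 \xrightarrow{w} B_2 \xrightarrow{v_2} V_2$ with $B_2 \in \cB_c$ and $w u = 0$.

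Choose generators of $B_2$ and lift their images in $V_2$ to $V_1$. Some regular sequence of length $c$ annihilates $B_2$ and all these lifts. Thus, we get a direct sum $B_3$ of complete intersections, an epimorphism $\pi: B_3 \to B_2$, and a map $v_3: B_3 \to V_1$ with $\rho v_3 = v_2 \pi$. The kernel $B$ of the epimorphism $(w, \pi): B_1 \oplus B_3 \to B_2$ belongs to $\cB_c$. The map $(u,0)$ sends $X$ to $B$, the map $(v_1, v_3)$ sends $B$ to $V$, and their composition is $\xi$.
\end{proof}

\begin{lemma} \label{lem-embed}
Let $\fa$ be an ideal generated by a regular sequence of length $c$. Then we have:
\begin{itemize}
\item[(a)] $H^c_{\fa}(F)$ is approximable for every free module $F$.
\item[(b)] If $\fa M = 0$ and $M$ has the resolution \eqref{eq-E}, then $M$ embeds into $H^c_{\fa}(E)$ with approximable cokernel.
\end{itemize}
\end{lemma}

\begin{proof}
If $\fa = (f_1,\ldots,f_c)$, then $H^c_{\fa}(R)$ is the ascending union of shifts of the modules $R/(f_1^n,\ldots,f_c^n)$. This gives (a).

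For (b), split \eqref{eq-E} into sequences $0 \to E_{j+1} \to F_j \to E_j \to 0$, where $E_0 = M$ and $E_c = E$. We have $H^i_{\fa}(R) = 0$ if $i \neq c$, and the functor $H^{c+1}_{\fa}$ vanishes. Hence, for $0 \leq j \leq c-1$ we obtain $H^{c-1}_{\fa}(E_j) \cong H^{c-1-j}_{\fa}(M)$ and an exact sequence
$$
0 \to H^{c-1-j}_{\fa}(M) \to H^c_{\fa}(E_{j+1}) \to H^c_{\fa}(F_j) \to H^c_{\fa}(E_j) \to 0.
$$
The module on the left is zero if $j < c-1$, and it is $M$ if $j = c-1$. Since $H^c_{\fa}(E_0) = 0$, Lemma \ref{lem-kernel} shows successively that the kernels of the maps $H^c_{\fa}(F_j) \to H^c_{\fa}(E_j)$ are approximable. The last of them is $H^c_{\fa}(E)/M$.
\end{proof}

Now we can prove the main result of this section.

\begin{proposition} \label{prop-common}
Let $M, M'$ be unmixed modules of codimension $c$ with $\Phi_c(M) = \Phi_c(M')$. Then there are an integer $s$ and exact sequences
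$$
0 \to M \to M'' \to P \to 0, \qquad 0 \to M'(s) \to M'' \to P' \to 0,
$$
where $P, P' \in \cP_c$ and $M''$ is unmixed of codimension $c$.
\end{proposition}

\begin{proof}
After shifting $M'$ and adding free summands to the resolutions, we may assume that $M$ and $M'$ have $E$-type resolutions with the same module $E$. Choose $\fa$ as in Lemma \ref{lem-embed} annihilating both. Then $M$ and $M'$ are submodules of $H := H^c_{\fa}(E)$ with approximable quotients. Factor the map $M' \to H/M$ through a module $P \in \cB_c$, and let $M''$ be the fiber product of $H$ and $P$ over $H/M$. It is an extension of $P$ by $M$, so it is finitely generated and unmixed. By construction, the inclusion of $M'$ into $H$ factors as
$$
M' \xrightarrow{\iota} M'' \xrightarrow{p} H.
$$
In particular, $\iota$ is injective. Put $P' := \coker \iota$.

Write $\tau_i := \Tor^R_i(-,K)$. By \eqref{eq-tor}, the functor $\tau_{c+1}$ turns each of the inclusions $M \subset M''$, $M \subset H$, and $M' \subset H$ into an isomorphism. Hence $\tau_{c+1}(p)$ is bijective, and then so is $\tau_{c+1}(\iota)$. Furthermore, $\tau_c(p \iota)$ is injective because $\tau_{c+1}(H/M') = 0$. Thus, $\tau_c(\iota)$ is injective. It follows that $\tau_{c+1}(P') = 0$, that is, $P' \in \cP_c$.
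\end{proof}

We record a second consequence. As usual, $K_0(\cP_c)$ denotes the Grothendieck group of $\cP_c$ with respect to short exact sequences. The argument is the one Thomason used for dense triangulated subcategories \cite{Th}.

\begin{corollary} \label{cor-dense}
If $K_0(\cP_c)$ is generated by classes of complete intersections, then $\cB_c = \cP_c$.
\end{corollary}

\begin{proof}
A perfect module $P$ of codimension $c$ has an $E$-type resolution where $E$ is free. By Lemmas \ref{lem-embed} and \ref{lem-kernel}, $P$ is approximable. Factoring its identity, we find $P' \in \cP_c$ with $P \oplus P' \in \cB_c$.

Write $P_1 \equiv P_2$ if $P_1 \oplus B_1 \cong P_2 \oplus B_2$ for some $B_1, B_2 \in \cB_c$. We have just seen that the equivalence classes of modules in $\cP_c$ form a group $\Gamma$ under direct sum. If $0 \to P_1 \to P_2 \to P_3 \to 0$ is exact in $\cP_c$, then $P_1' \oplus P_2 \oplus P_3'$ is an extension of modules in $\cB_c$, whence $P_2 \equiv P_1 \oplus P_3$. Thus, we get a homomorphism $K_0(\cP_c) \to \Gamma$, which is zero by assumption. So for each $P \in \cP_c$ there is $B \in \cB_c$ with $P \oplus B \in \cB_c$. This implies $P \in \cB_c$.
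\end{proof}

\section{Perfect modules and complete intersections} \label{sec-perfect}

The goal of this section is to verify the assumption of Corollary \ref{cor-dense}. Recall that the Chow group $CH^i(R)$ of a regular local ring is the free abelian group on the primes of height $i$ modulo the cycles of the modules $R/(\fq, g)$, where $\fq$ is a prime of height $i-1$ and $g \notin \fq$. We consider the following condition.
\begin{itemize}
\item[$(*)$] $R$ is a standard graded polynomial ring over a field, or $R$ is a regular local ring with $CH^i(R) = 0$ for all $i > 0$.
\end{itemize}
Every regular local ring containing a field satisfies $(*)$. This is part of Gersten's conjecture, proved for such rings by Quillen \cite{Qu} and Panin \cite{Pa}.

\begin{theorem} \label{thm-built}
If $R$ satisfies $(*)$, then $K_0(\cP_c)$ is generated by classes of complete intersections. Consequently, $\cB_c = \cP_c$.
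\end{theorem}

The analogous statement for cycles over a polynomial ring goes back to Claborn and Fossum \cite{CF}. We need it for the Grothendieck group of graded modules, so we give a proof.

For $i \geq 0$, let $G^i(R)$ be the Grothendieck group of the category of modules of codimension at least $i$. Let $C^i(R)$ be the subgroup generated by the complete intersections of codimension $i$; for $i = 0$ these are the modules $R(j)$. This subgroup is stable under shifts.

\begin{lemma} \label{lem-cut}
Let $\fq$ be a prime of height $c-1$ with $[R/\fq] \in C^{c-1}(R)$. Then $[R/(\fq,g)] \in C^c(R)$ for every $g \notin \fq$.
\end{lemma}

\begin{proof}
An expression of $[R/\fq]$ by complete intersections results from finitely many exact sequences. Let $\fq, \fq_1,\ldots,\fq_m$ be the primes of height $c-1$ in the supports of the modules involved. Then the expression is valid in the Grothendieck group of those modules of codimension at least $c-1$ whose support contains no other prime of height $c-1$. If $f \in \fm$ avoids $\fq, \fq_1,\ldots,\fq_m$, then
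$$
[X] \mapsto [X/fX] - [(0 :_X f)(-\deg f)]
$$
is a homomorphism from this group to $G^c(R)$ that takes complete intersections to complete intersections. Hence $[R/(\fq,f)] \in C^c(R)$.

Choose $a \in \fm \cap \fq_1 \cap \ldots \cap \fq_m$ of large degree with $a \notin \fq$. Choose $b, b' \in \fq$ outside all $\fq_i$ with $\deg b = \deg ag$ and $\deg b' = \deg a$. The above applies to $ag + b$ and to $a + b'$. Thus
$$
[(R/(\fq,g))(-\deg a)] = [R/(\fq, ag)] - [R/(\fq,a)]
$$
belongs to $C^c(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-built}]
A module of codimension at least $c$ is a module over some complete intersection $S = R/(f_1,\ldots,f_c)$. Its high syzygies over $S$ are maximal Cohen-Macaulay $S$-modules. They belong to $\cP_c$ because $R$ is regular. So the module has a finite resolution by modules in $\cP_c$, and the resolution theorem (\cite{Qu}, \S 4) gives $K_0(\cP_c) \cong G^c(R)$. In view of Corollary \ref{cor-dense}, it remains to show $G^c(R) = C^c(R)$. This equality is clear for $c = 0$.

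(I) Let $R$ be local. The vanishing of $CH^c(R)$ implies that $G^c(R)$ is generated by the image of $G^{c+1}(R)$ and the classes $[R/(\fq,g)]$, where $\fq$ has height $c-1$ and $g \notin \fq$. The latter classes map to zero in $G^{c-1}(R)$. Thus, descending induction on $c$ shows that they alone generate $G^c(R)$ for each $c \geq 1$. Now Lemma \ref{lem-cut} gives the claim by ascending induction on $c$.

(II) Let $R$ be a polynomial ring. We use induction on the number of variables and, for fixed $R = A[z]$, descending induction on $c \geq 1$. The image of $G^{c+1}(R) = C^{c+1}(R)$ in $G^c(R)$ is contained in $C^c(R)$. Using prime filtrations, it therefore suffices to show $[R/\fp] \in C^c(R)$ for every prime $\fp$ of height $c$. Put $\fq = \fp \cap A$. If $\fp = \fq R$, then we apply the exact functor $- \otimes_A R$ to the statement for $A$.

Otherwise $\fq$ has height $c-1$, and in the same way we get $[R/\fq R] \in C^{c-1}(R)$. Let $g \in \fp$ represent a non-zero element of $\fp/\fq R \subset (A/\fq)[z]$ of least degree in $z$. Passing to a homogeneous component, we may take $g$ homogeneous. The ideals $\fp$ and $(\fq R, g)$ agree after inverting $A \setminus \fq$. So each prime in the support of $\fp/(\fq R,g)$ contracts to a prime of $A$ that properly contains $\fq$. Such a prime has height greater than $c$, or it is extended from a prime of $A$ of height $c$. Hence $[\fp/(\fq R,g)] \in C^c(R)$ by the cases already treated. Since $[R/(\fq R,g)] \in C^c(R)$ by Lemma \ref{lem-cut}, we are done.
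\end{proof}

\section{The fibers of the maps $\Phi$ and $\Psi$} \label{sec-fibers}

In this section we determine to what extent $\Phi_c$ and $\Psi_c$ classify even module liaison classes. The ring $R$ is again any Gorenstein ring.

Put $DM := \Ext^c_R(M,R)$. On $\cP_c$ the functor $D$ is an exact duality. A non-zero module $C \in \cP_c$ is {\em quasi-Gorenstein} if $C \cong (DC)(s)$ for some $s$. For example, $P \oplus (DP)(s)$ satisfies this condition, with the same $s$, if $0 \neq P \in \cP_c$.

Let $M$ be unmixed of codimension $c$. For an epimorphism $\pi: Q \to M$ with $Q \in \cP_c$ we set $\lambda(\pi) := \coker D\pi$. If $Q \cong (DQ)(s)$ and $\pi$ is not injective, then $M$ is {\em directly linked} by $Q$ to $\lambda(\pi)(s)$, which is again unmixed of codimension $c$. This relation is symmetric (\cite{N-mod}, Section 3). We write $M \sim M'$ if $M$ and $M'$ are linked in an even number of steps, and $\cM_c$ for the set of these even classes. We use the following results of \cite{N-mod}.
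\begin{itemize}
\item[(L1)] $M \sim M(j) \sim M \oplus C$ for all $j \in \ZZ$ and all quasi-Gorenstein modules $C$ of codimension $c$ (Lemmas 3.11 and 3.14).
\item[(L2)] $\Phi_c$ is constant on even classes. If $M$ is directly linked to $N$, then the classes $\Psi_c(M)$ and $\Phi_c(N)$ are $R$-duals of each other (Proposition 5.6 and Theorem 5.7).
\end{itemize}
The second statement in (L2) may serve here as the definition of $\Psi_c$. For arbitrary $\pi: Q \to M$ as above, the epimorphism $(\pi,0): Q \oplus DQ \to M$ shows:
\begin{equation} \label{eq-link}
M \mbox{ is directly linked to } \lambda(\pi) \oplus Q.
\end{equation}

\begin{lemma} \label{lem-split}
Let $0 \to M \to M' \to P \to 0$ be exact, where $M$ is unmixed of codimension $c$ and $P \in \cP_c$. Then $M' \sim M \oplus P$.
\end{lemma}

\begin{proof}
Choose an epimorphism $\pi': Q' \to M'$ with $Q' \in \cP_c$. The kernel $Q$ of the induced map $\rho: Q' \to P$ is in $\cP_c$, and $\pi'$ restricts to an epimorphism $\pi: Q \to M$. Since $\Ext^{c+1}_R(P,R) = 0$, we get a map from the exact sequence $0 \to DP \to DM' \to DM \to 0$ to the exact sequence $0 \to DP \to DQ' \to DQ \to 0$ that is the identity on $DP$. Hence $\lambda(\pi') \cong \lambda(\pi)$ and $\lambda(\rho) \cong DQ$. Apply \eqref{eq-link} to $\pi'$ and to $\pi \oplus \rho$. It links $M'$ to $\lambda(\pi) \oplus Q'$, and it links $M \oplus P$ to $\lambda(\pi) \oplus Q' \oplus (Q \oplus DQ)$. We conclude by (L1).
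\end{proof}

Let $W_c(R)$ be the quotient of $K_0(\cP_c)$ by the subgroup generated by the quasi-Gorenstein modules.

\begin{theorem} \label{thm-fibers}
Let $R$ be a Gorenstein ring. Then we have:
\begin{itemize}
\item[(a)] Direct sum induces an action of $W_c(R)$ on $\cM_c$. Its orbits are the non-empty fibers of $\Phi_c$ as well as those of $\Psi_c$.
\item[(b)] The map $P \mapsto [P]$ induces a bijection from the set of liaison classes of perfect modules of codimension $c$ onto $W_c(R)$.
\end{itemize}
In particular, each of the maps $\Phi_c, \Psi_c$ is injective if and only if $W_c(R) = 0$.
\end{theorem}

\begin{proof}
(a) Let $P \in \cP_c$. If $C \cong (DC)(s)$ links $M$ to $N$, then $C \oplus P \oplus (DP)(s)$ links $M \oplus P$ to $N \oplus P$. Thus, adding $P$ is a well-defined self-map of $\cM_c$ that commutes with direct linkage. By (L1), adding $DP$ is its inverse, and quasi-Gorenstein modules act trivially. If $0 \to P_1 \to P_2 \to P_3 \to 0$ is exact in $\cP_c$, then $M \oplus P_2 \sim M \oplus P_1 \oplus P_3$ by Lemma \ref{lem-split}. So we get an action of $W_c(R)$.

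Clearly $\Phi_c(M \oplus P) = \Phi_c(M)$. Conversely, if $\Phi_c(M) = \Phi_c(M')$, then Proposition \ref{prop-common} and Lemma \ref{lem-split} give $M \oplus P \sim M'' \sim M'(s) \oplus P'$. By (L1), $M$ and $M'$ are in the same orbit. The claim for $\Psi_c$ follows from (L2) because the action commutes with direct linkage.

(b) The perfect modules form one fiber of $\Phi_c$, hence one orbit. Each of them is linked to itself by \eqref{eq-link}, so their liaison classes and even liaison classes agree. If $C \cong (DC)(s)$ links $P$ to $P'$, then there is an exact sequence $0 \to (DP)(s) \to C \to P' \to 0$. It gives $[P'] = -[(DP)(s)] = [P]$ in $W_c(R)$. Thus, $P \mapsto [P]$ is a well-defined equivariant map from an orbit to $W_c(R)$. Such a map is bijective.
\end{proof}

Complete intersections are quasi-Gorenstein. Hence Theorem \ref{thm-built} yields the following result.

\begin{corollary} \label{cor-inj}
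If $R$ satisfies $(*)$, then $\Phi_c$ and $\Psi_c$ are injective for all $c \geq 1$, and the perfect modules of codimension $c$ form one liaison class.
\end{corollary}

The images of these maps over a regular ring are described in \cite{N-mod}, Lemma 5.10. The next example shows that injectivity does require an assumption on $R$. For the failure of the glicci property over non-regular rings we refer to \cite{So}.

\begin{example} \label{ex-DHM}
Let $R$ be the localization of $K[x,y,u,v]/(xy-uv)$ at $(x,y,u,v)$, and let $A = R/(x,u)$. The function
$$
\chi(P) = \sum_i (-1)^i \length \Tor_i^R(P,A)
$$
is additive on $\cP_3$. Dutta, Hochster, and McLaughlin \cite{DHM} constructed a module in $\cP_3$ on which it takes the value $-1$. Let $F_{\bullet}$ be the minimal free resolution of any $P \in \cP_3$. Its dual resolves $DP$. Since $A$ is regular of dimension two and $F_{\bullet} \otimes A$ has homology of finite length, we get
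$$
\Tor_i^R(DP,A) \cong H^{3-i}(\Hom_A(F_{\bullet} \otimes A, A)) \cong \Ext^2_A(\Tor^R_{1-i}(P,A),A).
$$
Hence $\chi(DP) = -\chi(P)$. So $\chi$ vanishes on quasi-Gorenstein modules and induces an epimorphism $W_3(R) \to \ZZ$. Thus, the perfect $R$-modules of codimension three fall into infinitely many liaison classes.
\end{example}

\section{Filtrations of perfect modules} \label{sec-filt}

The construction of a module in $\cB_c$ may involve kernels and cokernels. For linking ideals we need a construction by extensions alone. The purpose of this section is to show that one exists after adding a free module over a suitable complete intersection.

Let $\uf$ and $\ux$ be regular sequences of length $c$ in $\fm$. We say that $\uf$ {\em divides} $\ux$ if $f_i$ divides $x_i$ for all $i$.

\begin{lemma} \label{lem-divide}
Let $P_1,\ldots,P_m \in \cB_c$, and let $\fb$ be an ideal of codimension $c$. Then $\fb$ contains a regular sequence $\ux$ of length $c$ such that each $P_i$ is built from complete intersections $(R/(\uf))(j)$ with $\uf$ dividing $\ux$, using only modules that are annihilated by $\ux$.
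\end{lemma}

\begin{proof}
Let $P_0$ be the quotient of $R$ by a regular sequence of length $c$ in $\fb$. There is a finite set $\cS$ of regular sequences such that $P_0,\ldots,P_m$ are built from shifts of the modules $R/(\uf)$, $\uf \in \cS$. Keeping this property, we will modify $\cS$ and choose $x_k$ for $k = 1,\ldots,c$ in turn, such that $x_1,\ldots,x_k$ is a regular sequence and $f_i$ divides $x_i$ for all $i \leq k$ and all $\uf \in \cS$.

Suppose $x_1,\ldots,x_{k-1}$ have been chosen. Let $\Delta$ be the set of associated primes of the ideal they generate. These primes have height $k-1$. Fix $\uf \in \cS$ and put $\fa = (f_i \mid i \neq k)$. No prime in $\Delta$ contains $(f_1,\ldots,f_k)$. Thus, by prime avoidance, there is in every large degree an element $b \in (f_1,\ldots,f_{k-1})$ such that each $\fp \in \Delta$ contains exactly one of $b$ and $f_k$. Choose $a \in \fm$ of large degree outside the primes in $\Delta$ and the associated primes of $\fa$, and take $\deg b = \deg a f_k$. Then $a$ and $a f_k + b$ avoid all primes in $\Delta$, and there is an exact sequence of complete intersections
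$$
0 \to (R/(\uf))(-\deg a) \to R/(\fa, a f_k + b) \to R/(\fa, a) \to 0.
$$
So we may replace $\uf$ by the two sequences in which $f_k$ is changed to $a$ and to $a f_k + b$, respectively. Do this for every $\uf \in \cS$, and let $x_k$ be the product of all the new $k$-th entries. This completes step $k$.

Now fix constructions of $P_0,\ldots,P_m$ from the final set $\cS$. They involve finitely many modules, and all of these are supported in $V(\ux)$. After replacing the $x_i$ by suitable powers, $\ux$ annihilates them. In particular, it annihilates $P_0$, so it lies in $\fb$.
\end{proof}

\begin{proposition} \label{prop-filt}
In the situation of Lemma \ref{lem-divide}, put $S = R/(\ux)$. Then for each $i$ there is a free $S$-module $L_i$ such that $P_i \oplus L_i$ has a finite filtration whose factors are shifts of maximal Cohen-Macaulay $S$-modules of the form $S/hS$. Here $h = 0$ is allowed.
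\end{proposition}

\begin{proof}
The functor $X \mapsto X^{\dagger} := \Hom_S(X,S)$ is an exact duality on maximal Cohen-Macaulay $S$-modules. Call an $S$-module {\em filtered} if it has a finite filtration whose factors are shifts of modules $R/(\uf)$ with $\uf$ dividing $\ux$. Free $S$-modules are filtered. Since $R/(\uf)$ is a Gorenstein ring, $(R/(\uf))^{\dagger}$ is a shift of $R/(\uf)$. Thus, duals of filtered modules are filtered. Let $\cA$ be the class of $S$-modules that become filtered after adding a free $S$-module. It consists of maximal Cohen-Macaulay modules. It is closed under extensions, under $\dagger$, and under adding or removing free summands.

(I) {\em The class $\cA$ is closed under taking syzygies over $S$.} By the horseshoe lemma and Schanuel's lemma, it suffices to show that $\uf S = (\uf)/(\ux)$ is filtered if $\uf$ divides $\ux$. Consider the complete intersection ideals $J_k = (f_1,\ldots,f_k,x_{k+1},\ldots,x_c)$. They increase from $J_0 = (\ux)$ to $J_c = (\uf)$, and $J_k/J_{k-1}$ is a shift of
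$$
R/(J_{k-1} : f_k) = R/(f_1,\ldots,f_{k-1}, x_k/f_k, x_{k+1},\ldots,x_c).
$$
This module is zero or of the required form.

(II) {\em Each $P_i$ belongs to $\cA$.} Let $0 \to X_1 \to X_2 \to X_3 \to 0$ be an exact sequence of maximal Cohen-Macaulay $S$-modules. Write $X_3 = L/Y$ with $L$ free. Lifting $L \to X_3$ to $X_2$, we get an exact sequence
$$
0 \to Y \to X_1 \oplus L \to X_2 \to 0.
$$
Hence, by (I), $X_2, X_3 \in \cA$ implies $X_1 \in \cA$. Dually, $X_1, X_2 \in \cA$ implies $X_3 \in \cA$. The modules in $\cP_c$ annihilated by $\ux$ are maximal Cohen-Macaulay over $S$. So the claim follows from Lemma \ref{lem-divide}.

(III) By (I) and (II) there is an exact sequence $0 \to X \to L \to P_i \to 0$, where $L$ is free and $X$ is filtered. Thus, $P_i^{\dagger}$ is a syzygy of the filtered module $X^{\dagger}$. The horseshoe lemma provides another syzygy of $X^{\dagger}$ that has a filtration by shifts of ideals $\uf S$. By Schanuel's lemma, the sum of $P_i^{\dagger}$ and a free module has a filtration by shifts of such ideals and of $S$. Now dualize. We have $(\uf S)^{\dagger} \cong S/(0 :_S \uf)$, and the ideal $0 :_S \uf \cong (R/(\uf))^{\dagger}$ is principal. This gives the desired filtration.
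\end{proof}

\section{Liaison in codimension two} \label{sec-two}

In this section $T$ is a local or standard graded Gorenstein ring of dimension at least two, with maximal ideal $\fm$. It need not be reduced. We write $N^* = \Hom_T(N,T)$.

Two ideals $I, J$ are {\em G-linked} by an ideal $\fg$ of the same codimension if $T/\fg$ is a Gorenstein ring, $\fg : I = J$, and $\fg : J = I$. We do not require $\fg$ to have finite projective dimension over $T$. Recall that if $I$ is unmixed and properly contains such an ideal $\fg$, then $\fg : I$ is unmixed and G-linked to $I$ (cf.\ \cite{PS}). Our goal is to attach to each unmixed $T$-module of codimension two an even G-liaison class of ideals that does not change along the filtrations of Proposition \ref{prop-filt}.

We begin with a result on basic elements that is valid over any field. Let $\Pi$ be the set of (homogeneous) primes of $T$ of height one. A finite subset of $\Pi$ is {\em covering} if every minimal prime of $T$ is contained in one of its members. An open subset of $\Spec T$ that contains a covering set contains all minimal primes, hence all but finitely many members of $\Pi$. If $Y$ is a quotient of a module $N$, then $t \in N$ is {\em basic in $Y$ at $\fp$} if its image in $Y(\fp) := Y_{\fp}/\fp Y_{\fp}$ is non-zero.

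\begin{lemma} \label{lem-basic}
For $i = 1, 2$, let $Y_i$ be a quotient of $N$ that is free of rank at least two at every $\fp \in \Pi$, and let $Z_i$ be a quotient of $Y_i$. Let $\Sigma \subset \Pi$ be finite. Then there is $t \in \fm N$ that, for $i = 1,2$, is basic in $Y_i$ at all $\fp \in \Pi$ and basic in $Z_i$ at all $\fp \in \Sigma \cap \Supp Z_i$.
\end{lemma}

\begin{proof}
Suppose that at each of finitely many $\fp \in \Pi$ we prescribe two quotients of $N$ having $\fp$ in their support. Then some element of $N$ is basic at each of these primes in the two prescribed quotients. Indeed, for a single $\fp$, pick $v_1, v_2$ of the same degree that are basic in the first and the second quotient, respectively. One of $v_1, v_2, v_1 + v_2$ is basic in both; call it $v_{\fp}$. Now take $\sum b_{\fp} v_{\fp}$, where $b_{\fp} \notin \fp$ has suitable degree and lies in the other given primes.

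We may enlarge $\Sigma$ to a covering set. Choose $u \in N$ that is basic as required at the primes in $\Sigma$. The set $\Sigma_0$ of primes in $\Pi$ at which $u$ fails to be basic in some $Y_i$ is finite and disjoint from $\Sigma$. Choose $w \in N$ that is basic in $Y_1, Y_2$ at $\Sigma_0$ and basic in $Y_1/Tu, Y_2/Tu$ at $\Sigma$. Let $\Sigma_1$ consist of $\Sigma$ and of the primes $\fp \in \Pi \setminus \Sigma_0$ such that $u, w$ are linearly dependent in some $Y_i(\fp)$. This set is finite, too.

Pick a non-zero divisor $a \in \fm$ that lies in all primes of $\Sigma_0$ and in none of $\Sigma_1$. Pick $b \in \fm$ that lies in all primes of $\Sigma_1$ and in no prime of height one containing $a$. Such elements $b$ exist in all large degrees. So, replacing $a$ by a power, we can arrange that $t = a u + b w$ is homogeneous. If $\fp \in \Sigma_1$, then $t$ is a non-zero multiple of $u$ in $N(\fp)$. If $\fp \in \Sigma_0$, then it is a non-zero multiple of $w$. For the remaining $\fp \in \Pi$, the elements $u, w$ are independent in both $Y_i(\fp)$, and $(a,b) \not\subset \fp$. Thus $t$ is as required.
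\end{proof}

A module $N$ is {\em orientable} of rank $r$ if, outside a closed subset of codimension at least two, it is locally free of rank $r$ with trivial determinant. A reflexive orientable module of rank one is free.

\begin{definition} \label{def-adm}
A $T$-module $N$ is {\em admissible} if it is reflexive and orientable and $\Ext^1_T(N,T) = 0$. If its rank $r$ is at least two, then a {\em Bourbaki system} in $N$ is a sequence $\us = s_1,\ldots,s_{r-1}$ that is linearly independent in $N(\fp)$ for all $\fp \in \Pi$ and such that $N/(\us)$ is not cyclic.
\end{definition}

The last condition is automatic if some $s_i$ lies in $\fm N$, because $N$ needs at least $r$ generators. Hence Bourbaki systems exist by repeated use of Lemma \ref{lem-basic}.

A Bourbaki system is a basis of a free submodule $L$, and $N/L$ is orientable of rank one. By the depth lemma, $N/L$ has depth at least one at primes of height two and depth at least two at primes of larger height. Thus, it embeds into its double dual, which is free. We obtain an exact sequence
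\begin{equation} \label{eq-bour}
0 \to L \to N \to I(a) \to 0,
\end{equation}
where $I$ is an unmixed ideal of codimension two. We call $I$ a {\em Bourbaki ideal} of $N$. Conversely, in any sequence \eqref{eq-bour} with $L$ free and $I$ of codimension two, a basis of $L$ is a Bourbaki system.

\begin{lemma} \label{lem-rao}
Bourbaki ideals of stably equivalent admissible modules are linked in an even number of steps by complete intersections of $T$.
\end{lemma}

\begin{proof}
A Bourbaki ideal of $N$ is also one of $N(j) \oplus F$ if $F$ is free. So it suffices to compare two Bourbaki systems $\us, \us'$ in the same module $N$, say of rank $r$. Call two systems {\em adjacent} if they differ in one position only and their $r$ elements together form a basis of $N$ at every minimal prime. Suppose $\us$ and $\us'$ agree in the positions before $i$. Apply Lemma \ref{lem-basic} to a covering set $\Sigma$ and
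$$
Y_1 = N/(s_j \mid j \neq i), \quad Z_1 = N/(\us), \quad Y_2 = N/(s'_j \mid j \neq i), \quad Z_2 = N/(\us').
$$
Replacing $s_i$ and $s_i'$ by the resulting element $t$, we get Bourbaki systems that are adjacent to $\us$ and $\us'$, respectively, and agree in the first $i$ positions. Hence we may assume that $\us$ and $\us'$ are adjacent.

Let $I, I'$ be the corresponding ideals. Up to shifts, $N/(\us,\us')$ is isomorphic both to $I/(f)$ and to $I'/(f')$, where $f, f'$ are non-zero divisors. Choose $g \in \fm I$ such that $f, g$ is a regular sequence, and let $g' \in I'$ correspond to $g$. Then $I/(f,g)$ and $I'/(f',g')$ are isomorphic up to shift. They have codimension at least two, so $f', g'$ is a regular sequence. They are non-zero by Nakayama's lemma. Their common annihilator $(f,g) : I = (f',g') : I'$ is linked to both $I$ and $I'$.
\end{proof}

Thus, for an admissible module $N$, the Bourbaki ideals of all admissible modules stably equivalent to $N$ lie in one even G-liaison class. We denote it by $\beta(N)$.

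Now let $M$ be an unmixed $T$-module of codimension two with $E$-type resolution $0 \to E \to F_1 \to F_0 \to M \to 0$ over $T$. We put $N_M := E^*$. This module is determined by $M$ up to free summands.

\begin{lemma} \label{lem-NM}
The module $N_M$ is admissible. If $M = T/J$ and $I$ is linked to $J$ by a complete intersection of $T$, then $I \in \beta(N_M)$.
\end{lemma}

\begin{proof}
The module $E^*$ is reflexive. It is orientable because $F_1 \to F_0$ is surjective outside $\Supp M$. Put $B = \coker(F_0^* \to F_1^*)$. Then $\Ext^1_T(B,T) \cong M$, and there is an exact sequence
$$
0 \to B \to E^* \to \Ext^2_T(M,T) \to 0.
$$
Its last term has codimension two, so $\Ext^1_T(E^*,T)$ embeds into $M$. At primes of height two $E^*$ is maximal Cohen-Macaulay, hence $\Ext^1_T(E^*,T)$ vanishes there. As $M$ is unmixed, we get $\Ext^1_T(E^*,T) = 0$.

For the second claim, the usual mapping cone (\cite{N-mod}, Proposition 5.6, over $T$ with $c = 2$) gives an exact sequence $0 \to L \to E^*(j) \oplus F \to I \to 0$ with free modules $L$ and $F$.
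\end{proof}

The next result is the only place where we link ideals by ideals that need not be complete intersections.

\begin{proposition} \label{prop-rank2}
Let $0 \to A \to N \to N' \to 0$ be exact, where $N, N'$ are admissible and $A$ is a maximal Cohen-Macaulay module of rank two. Then $\beta(N) = \beta(N')$.
\end{proposition}

\begin{proof}
Adding a free module to $N$ and $N'$, we may assume that $N$ has rank $r \geq 3$. We proceed in three steps.

(I) We construct a Bourbaki system $\us$ in $N$, contained in $\fm N$, such that $X := N'/(\us)$ has codimension at least two. By Lemma \ref{lem-basic} there are $s_1,\ldots,s_{r-3} \in \fm N$ that are independent in $N'(\fp)$ for all $\fp \in \Pi$. Let $Y$ and $Z$ be the quotients of $N$ and $N'$ by these elements. At each $\fp \in \Pi$ they are free of rank three and one, respectively. Choose $s_{r-2} \in \fm N$ that is basic in $Y$ at all of $\Pi$ and basic in $Z$ at a covering set. Then $Z/T s_{r-2}$ is supported at only finitely many primes in $\Pi$, and it is cyclic there. Finally, choose $s_{r-1} \in \fm N$ that is basic in $Y/T s_{r-2}$ at all of $\Pi$ and basic in $Z/T s_{r-2}$ at these finitely many primes. Then $\us$ is as desired. Note that $X \neq 0$ by Nakayama's lemma.

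(II) Let \eqref{eq-bour} be the sequence given by $\us$, and define $L_0$ by the exact sequence
\begin{equation} \label{eq-four}
0 \to L_0 \to L \to N' \to X \to 0.
\end{equation}
The module $L_0$ is reflexive and orientable of rank one, so $L_0 \cong T(-b)$ for some $b$. The Snake lemma provides the exact sequence
$$
0 \to T(-b) \to A \to I(a) \to X \to 0.
$$
Write the image of $A$ as $\fg(a)$. Then $\fg \subsetneq I$ and $(I/\fg)(a) \cong X$, so $\fg$ has codimension two. Since $A$ is maximal Cohen-Macaulay, dualizing $0 \to T(-b) \to A \to \fg(a) \to 0$ shows that $\Ext^i_T(T/\fg,T)$ is zero for $i > 2$ and cyclic for $i = 2$. Thus, $T/\fg$ is a Gorenstein ring. It follows that $I$ is G-linked to
$$
J := \fg : I = \Ann X.
$$

(III) We claim that $N_{T/J}$ is stably equivalent to $N'$. Put $B = L/L_0$. Since $X$ has codimension two, $B^* \cong (N')^*$. Using $\Ext^1_T(N',T) = 0$, we get from \eqref{eq-four} the exact sequences
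\begin{gather*}
0 \to (N')^* \to L^* \to T(b) \to \Ext^1_T(B,T) \to 0, \\
0 \to \Ext^1_T(B,T) \to \Ext^2_T(X,T) \to \Ext^2_T(N',T).
\end{gather*}
By the first one, $\Ext^1_T(B,T) \cong (T/J_0)(b)$ for an ideal $J_0$. The module $\Ext^2_T(X,T)$ is a shift of $\Hom_T(X,T/\fg)$. So, by the second sequence, all associated primes of $T/J_0$ have height two. At any prime $\fp$ of height two, $\Ext^2_T(N',T)$ vanishes, hence $(T/J_0)_{\fp}$ is the Matlis dual of the module $X_{\fp}$ of finite length. Comparing annihilators gives $(J_0)_{\fp} = J_{\fp}$. Since $J$ is unmixed as well, we obtain $J_0 = J$. Thus, the first sequence is an $E$-type resolution of $(T/J)(b)$, and the claim follows because $N'$ is reflexive.

Now link $J$ by a complete intersection. By Lemma \ref{lem-NM} the residual ideal is in $\beta(N')$. It is G-linked in two steps to $I \in \beta(N)$.
\end{proof}

\begin{corollary} \label{cor-step}
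Let $0 \to M \to M' \to (T/\fa)(j) \to 0$ be exact, where $M$ is unmixed of codimension two and $\fa$ is a Cohen-Macaulay ideal of codimension two that can be generated by three elements. Then $\beta(N_M) = \beta(N_{M'})$.
\end{corollary}

\begin{proof}
The module $M'$ is unmixed of codimension two. The module $E''$ of relations on three generators of $\fa$ is maximal Cohen-Macaulay of rank two. The horseshoe lemma gives an exact sequence $0 \to E \to E' \to E''(j) \to 0$, where $E, E'$ are second syzygies of $M, M'$. Its dual $0 \to E''(j)^* \to N_{M'} \to N_M \to 0$ is exact, so Proposition \ref{prop-rank2} applies.
\end{proof}

\begin{remark} \label{rem-comparison}
Lemma \ref{lem-rao} is a form of Rao's theorem (cf.\ \cite{Rao}, \cite{N-gor}, \cite{Ha-rao}). The connection between Gorenstein links and extensions by maximal Cohen-Macaulay modules of rank two, which underlies Proposition \ref{prop-rank2}, was found in \cite{CDH} for normal arithmetically Gorenstein schemes. Somasundaram \cite{So} extended these tools to Cohen-Macaulay ideals in rings that need not be normal, and he constructed the required filtrations in small dimension and for monomial ideals. We have included proofs because we need non-reduced rings, ideals that are not Cohen-Macaulay, and arbitrary fields at the same time. The new ingredients for the general case are Proposition \ref{prop-common} and the filtrations obtained from Theorem \ref{thm-built} and Proposition \ref{prop-filt}.
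\end{remark}

\section{Gorenstein liaison classes of ideals} \label{sec-ideals}

We are now ready for the main result.

\begin{theorem} \label{thm-main}
Let $R$ be a standard graded polynomial ring over a field, a regular local ring containing a field, or any other ring satisfying $(*)$. For unmixed ideals $I, J \subset R$ of codimension $c \geq 1$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $I$ and $J$ are in the same even Gorenstein liaison class.
\item[(b)] $R/I$ and $R/J$ are in the same even module liaison class.
\item[(c)] The $c$-th syzygy modules of $R/I$ and $R/J$ are stably equivalent.
\end{itemize}
\end{theorem}

\begin{proof}
A Gorenstein link of ideals is a link of their quotient modules (\cite{N-mod}, Lemma 3.19), so (a) implies (b). By (L2), (b) implies (c).

Assume (c). If $c = 1$, then $I$ and $J$ are principal, and both are directly linked to $I$, by $I^2$ and $IJ$, respectively. Let $c \geq 2$. Proposition \ref{prop-common} provides an unmixed module $M$ of codimension $c$ and exact sequences
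$$
0 \to R/I \to M \to P_1 \to 0, \qquad 0 \to (R/J)(s) \to M \to P_2 \to 0
$$
with $P_1, P_2 \in \cP_c$. By Theorem \ref{thm-built} these two modules are in $\cB_c$. Apply Lemma \ref{lem-divide} and Proposition \ref{prop-filt} to them, with $\fb = \Ann M$. We obtain a regular sequence $\ux$ that annihilates $M$ and free modules $L_1, L_2$ over $S = R/(\ux)$. In particular, $\ux$ lies in $I \cap J$. Put
$$
T := R/(x_1,\ldots,x_{c-2}).
$$
Pull back the filtration of $P_1 \oplus L_1$ to $M \oplus L_1$. This gives a chain of $T$-modules
$$
R/I = M_0 \subset M_1 \subset \ldots \subset M_k = M \oplus L_1
$$
whose factors are shifts of Cohen-Macaulay modules $T/(x_{c-1},x_c,h)$ of codimension two. There is also such a chain from $M$ to $M \oplus L_1$, with $h = 0$ in each step. Hence Corollary \ref{cor-step} yields $\beta(N_{R/I}) = \beta(N_M)$. The same argument applies to $(R/J)(s)$. As $\beta$ is not affected by shifts, we get
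$$
\beta(N_{R/I}) = \beta(N_{R/J}).
$$
By Lemma \ref{lem-NM}, each of the ideals $IT$ and $JT$ is directly linked to a member of this even class. So $IT$ and $JT$ are G-linked in $T$ in an even number of steps.

Finally, take preimages in $R$ of all ideals in this chain of links. This preserves ideal quotients and residue class rings. Since $R$ is regular, the preimages of the linking ideals are Gorenstein ideals of codimension $c$. This proves (a).
\end{proof}

The $c$-th syzygy module of $R/I$ is free if and only if $R/I$ is Cohen-Macaulay. Thus, we obtain the answer to the question raised in \cite{KMMNP}.

\begin{corollary} \label{cor-glicci}
If $R$ satisfies $(*)$, then every Cohen-Macaulay ideal of positive codimension is glicci. In particular, for every field $K$ and $1 \leq c \leq n$, the arithmetically Cohen-Macaulay subschemes of $\PP^n_K$ of codimension $c$ form one Gorenstein liaison class.
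\end{corollary}

For curves, the theorem takes the form that is familiar from $\PP^3$.

\begin{corollary} \label{cor-curves}
Two equidimensional, locally Cohen-Macaulay curves in $\PP^n_K$, $n \geq 3$, are in the same even Gorenstein liaison class if and only if their Hartshorne-Rao modules are isomorphic up to shift.
\end{corollary}

\begin{proof}
The saturated ideal $I$ of such a curve is unmixed of codimension $n-1$, and its Hartshorne-Rao module is $H^1_{\fm}(R/I)$. The $(n-1)$-st syzygy module $E$ of $R/I$ has a free resolution $0 \to F_n \to F_{n-1} \to E \to 0$. The dual map $F_{n-1}^* \to F_n^*$ presents $\Ext^1_R(E,R) \cong \Ext^n_R(R/I,R)$, which is a shift of the $K$-dual of $H^1_{\fm}(R/I)$. A free presentation is unique up to trivial summands. Hence the stable equivalence class of $E$ and the Hartshorne-Rao module up to shift determine each other. Now apply Theorem \ref{thm-main}.
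\end{proof}

\begin{remark}
The links in Theorem \ref{thm-main} are algebraic links, and they are homogeneous in the graded case. We do not claim that they can be chosen to be geometric, and the proof gives no bounds on their number or their degrees.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CDH} M.\ Casanellas, E.\ Drozd, R.\ Hartshorne, {\em Gorenstein liaison and ACM sheaves}, J.\ Reine Angew.\ Math.\ {\bf 584} (2005), 149--171.

\bibitem{CF} L.\ Claborn, R.\ Fossum, {\em Generalizations of the notion of class group}, Illinois J.\ Math.\ {\bf 12} (1968), 228--253.

\bibitem{DHM} S.\ P.\ Dutta, M.\ Hochster, J.\ E.\ McLaughlin, {\em Modules of finite projective dimension with negative intersection multiplicities}, Invent.\ Math.\ {\bf 79} (1985), 253--291.

\bibitem{EHS} D.\ Eisenbud, R.\ Hartshorne, F.-O.\ Schreyer, {\em Twenty points in $\PP^3$}, in: Recent advances in algebraic geometry, London Math.\ Soc.\ Lecture Note Ser.\ {\bf 417}, Cambridge Univ.\ Press, 2015.

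\bibitem{Gorla} E.\ Gorla, {\em A generalized Gaeta's theorem}, Compos.\ Math.\ {\bf 144} (2008), 689--704.

\bibitem{Ha-ex} R.\ Hartshorne, {\em Some examples of Gorenstein liaison in codimension three}, Collect.\ Math.\ {\bf 53} (2002), 21--48.

\bibitem{Ha-rao} R.\ Hartshorne, {\em On Rao's theorems and the Lazarsfeld-Rao property}, Ann.\ Fac.\ Sci.\ Toulouse Math.\ (6) {\bf 12} (2003), 375--393.

\bibitem{KMMNP} J.\ Kleppe, J.\ Migliore, R.\ M.\ Mir\'o-Roig, U.\ Nagel, C.\ Peterson, {\em Gorenstein liaison, complete intersection liaison invariants and unobstructedness}, Mem.\ Amer.\ Math.\ Soc.\ {\bf 154} (2001), no.\ 732.

\bibitem{MN} J.\ Migliore, U.\ Nagel, {\em Glicci ideals}, Compos.\ Math.\ {\bf 149} (2013), 1583--1591.

\bibitem{N-gor} U.\ Nagel, {\em Even liaison classes generated by Gorenstein linkage}, J.\ Algebra {\bf 209} (1998), 543--584.

\bibitem{N-mod} U.\ Nagel, {\em Liaison classes of modules}, J.\ Algebra {\bf 284} (2005), 236--272; numbering as in arXiv:math/0409496.

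\bibitem{Pa} I.\ Panin, {\em The equicharacteristic case of the Gersten conjecture}, Proc.\ Steklov Inst.\ Math.\ {\bf 241} (2003), 154--163.

\bibitem{PS} C.\ Peskine, L.\ Szpiro, {\em Liaison des vari\'et\'es alg\'ebriques.\ I}, Invent.\ Math.\ {\bf 26} (1974), 271--302.

\bibitem{Qu} D.\ Quillen, {\em Higher algebraic $K$-theory.\ I}, in: Lecture Notes in Math.\ {\bf 341}, Springer, 1973, 85--147.

\bibitem{Rao} A.\ P.\ Rao, {\em Liaison equivalence classes}, Math.\ Ann.\ {\bf 258} (1981), 169--173.

\bibitem{So} S.\ Somasundaram, {\em Gorenstein linkage of ideals and doubly layered filtrations of MCM modules}, Preprint, 2026, arXiv:2611.21901.

\bibitem{Th} R.\ W.\ Thomason, {\em The classification of triangulated subcategories}, Compositio Math.\ {\bf 105} (1997), 1--27.

\end{thebibliography}

\end{document}
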